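\documentclass{amsart}
\usepackage[a4paper,margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{construction}[thm]{Construction}
\newtheorem{setup}[thm]{Set-up}
\newtheorem{axiom}[thm]{Axiom}
\newtheorem{notation}[thm]{Notation}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\cO}{\mathcal O}\newcommand{\cV}{\mathcal V}\newcommand{\cL}{\mathcal L}
\newcommand{\sD}{\mathsf D}\newcommand{\sT}{\mathsf T}\newcommand{\sJ}{\mathsf J}
\newcommand{\sN}{\mathsf N}\newcommand{\sH}{\mathsf H}
\newcommand{\fn}{\mathfrak n}\newcommand{\fX}{\mathfrak X}
\newcommand{\dR}{\mathrm{dR}}\newcommand{\cris}{\mathrm{cris}}
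\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Fil}{Fil}\DeclareMathOperator{\ad}{ad}

\begin{document}
\title[Supercuspidal types in $p$-adic families]{Galois representations of supercuspidal type in $p$-adic families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V$ be an $n$-dimensional potentially crystalline representation of a $p$-adic field, and suppose that wild inertia acts on its Weil--Deligne representation through an abelian group (this is automatic if $p>n$). We show that $V$ lies in a $p$-adic family in which all Hodge--Tate weights move independently, and whose classical members are de Rham with the inertial type of $V$. No triangulation is needed; the main case is the supercuspidal one. The family is rigid analytic for toral types. In general it is continuous on a set of weights defined by a non-Liouville condition. As a consequence, under irreducibility and non-criticality conditions, conjugate self-dual automorphic Galois representations that are supercuspidal at $p$ vary in families of geometric Galois representations with all weights moving.
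\end{abstract}

\subjclass[2020]{Primary 11F80; Secondary 11F85, 12H25.}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper constructs $p$-adic families of varying weight through Galois representations that have no triangulation. Our starting point is the work of Gao--Wang \cite{GW26}, who study a Galois representation through its germ at the de Rham point of the Fargues--Fontaine curve. The cohomology of this germ is infinite dimensional for a dense set of Liouville weights, so it behaves badly when the weight varies. We replace the germ by a disc so large that wild ramification is visible on its boundary. The relevant cohomology of the boundary then vanishes for all nearby weights. This allows us to cut out the disc, deform it, and glue it back.

We state the local results in \S\ref{ss:local} and the global result in \S\ref{ss:global}. Earlier work is discussed in \S\ref{ss:compare}.

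Throughout, $K/\Q_p$ is a finite extension, and $P_K\subset I_K\subset W_K\subset G_K$ are its wild inertia, inertia, Weil and Galois groups. Coefficients lie in a finite extension $E/\Q_p$, which we enlarge freely. Let $V$ be a de Rham representation of dimension $n$, with Weil--Deligne representation $\tau$. Its \emph{inertial type} is $\tau|_{I_K}$. Put $d=n[K:\Q_p]$. A \emph{labelling} of its Hodge--Tate weights is a vector $h=(h_{\sigma,i})\in\Z^d$ listing the $n$ weights at each $\sigma:K\to E$. We call $h$ \emph{dominant} if $h_{\sigma,1}<\dots<h_{\sigma,n}$ for all $\sigma$.

If $\tau$ is a sum of characters, then $V$ is trianguline, and its weights can be moved by deforming the rank one pieces. This is the local mechanism behind Hida and Coleman families \cite{Kis03,BC09}. If $\tau$ is irreducible, that is, supercuspidal, there are no such pieces. The paraboline families of Breuil--Ding \cite{BD21} then consist of twists, so the differences of the weights stay fixed.

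\subsection{Local results}\label{ss:local}

\begin{defn}
We call $V$ \emph{essentially tame} if it is potentially crystalline and $\tau(P_K)$ is abelian. We call it \emph{toral} if, in addition, each irreducible constituent of $\tau$ is multiplicity free on $P_K$.
\end{defn}

The group $\tau(P_K)$ is abelian if $p>n$, and also if $\tau$ is irreducible and $p\nmid n$.

\begin{defn}\label{def:Omega}
A \emph{resonance datum} is a finite set $\cL$ of pairs $(e,\ell)$, where $e\ge2$ is an integer and $\ell$ is a linear form in $d$ variables with rational coefficients. It defines the compact \emph{non-resonant sets}
\[
\Omega_m=\{\kappa\in p^m\Z_p^d:\ |j+\ell(\kappa)|_p\ge j^{-2}\ \text{ for all }(e,\ell)\in\cL,\ j\in\Z\setminus e\Z\}.
\]
\end{defn}

These sets contain $0$. In a sufficiently divisible lattice $N\Z^d$ they have density as close to $1$ as we wish (Lemma \ref{lem:density}).

\begin{introthm}[Local families, cf.~Thm \ref{thm:local}]\label{A}
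Let $V$ be essentially tame. There are a labelling $h$ of its weights, an integer $N\ge1$, a non-resonant set $\Omega$, and a continuous representation
\[ G_K\to\GL_n(C(\Omega,E)),\qquad\text{with specializations }V_\kappa\ (\kappa\in\Omega),\]
such that the following hold.
\begin{enumerate}
\item $V_0\simeq V$.
\item If $\kappa\in\Omega\cap N\Z^d$ and $h+\kappa$ is dominant, then $V_\kappa$ is de Rham, with Hodge--Tate weights $h+\kappa$ and the inertial type of $V$.
\item If $V$ is toral, one can take $\Omega=p^m\Z_p^d$, with matrix entries in the Tate algebra $E\langle\kappa/p^m\rangle$.
\end{enumerate}
\end{introthm}

There is no condition on $K$, on the Hodge filtration, or on the residual representation. In particular, if $p>n$, then every potentially crystalline representation is congruent, modulo any power of $p$, to de Rham representations of the same inertial type with arbitrarily regular weights.

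\begin{proof}[Idea of proof]
Suppose $\tau$ is irreducible. It is then induced from a character, and away from the zeros of $t$ the $(\varphi,\Gamma)$-module of $V$ is induced from a rank one module. This part deforms with the character. On suitable regions around the zeros of $t$ the module is triangular. This part deforms because $\Gamma$ has cohomological dimension one. To glue the two parts, we must split the triangular deformation on the boundary of each region. Where two characters differ on wild inertia, a splitting always exists. Where they differ only on tame inertia, small divisors appear, and these account for $\Omega$. The gluing matrix may have an essential singularity inside the region. At dominant integral weights a differential equation forces it to be meromorphic, and this gives (2).
\end{proof}

Bloch--Kato subspaces vary in these families as they do in ordinary ones.

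\begin{introthm}[Bloch--Kato subspaces, cf.~Thm \ref{thm:BK}]\label{B}
Suppose that $K/\Q_p$ is tamely ramified, $n\ge2$, $\tau$ is irreducible, and $V$ is toral with distinct weights at each embedding. The analytic family in Theorem \ref{A} can be chosen with $h$ dominant and with the following property. There are cocycles $c_1(\kappa),\dots,c_s(\kappa)$, analytic in $\kappa$, which form a basis of $H^1_f(G_K,V_\kappa)$ whenever $\kappa$ is as in Theorem \ref{A}(2) and $h+\kappa$ and $h$ are negative at the same indices.
\end{introthm}

\subsection{Global results}\label{ss:global}

Non-criticality is defined in Def \ref{def:ordering}. For a fixed irreducible $\tau$ and fixed regular weights, it is a Zariski open and dense condition on the Hodge filtration.

\begin{introthm}[Global families, cf.~\S\ref{sec:global}]\label{C}
Let $F$ be an imaginary CM field in which every $p$-adic place $v$ of $F^+$ splits, and choose $\tilde v\mid v$. Let $\rho:G_F\to\GL_n(E)$ be attached to a regular algebraic, conjugate self-dual, cuspidal automorphic representation $\pi$ of $\GL_n(\mathbb A_F)$. Let $\mathcal S$ be the set of places of $F^+$ that divide $p\infty$ or at which $F$ or $\pi$ ramifies. Assume that
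\begin{enumerate}
\item $\rho|_{G_{F(\mu_{p^\infty})}}$ is absolutely irreducible;
\item $\rho|_{G_{F_{\tilde v}}}$ is essentially tame and non-critical for each $v\mid p$.
\end{enumerate}
Put $d=n[F^+:\Q]$, and let $h\in\Z^d$ be the dominant labelling of the weights at the places $\tilde v$. There are an integer $N\ge1$, a non-resonant set $\Omega\subset\Z_p^d$, and a continuous representation $G_F\to\GL_n(C(\Omega,E))$, unramified outside $\mathcal S$ and polarized with the multiplier of $\rho$, such that $\rho_0\simeq\rho$ and the following holds. If $\kappa\in\Omega\cap N\Z^d$ and $h+\kappa$ is dominant, then $\rho_\kappa$ is de Rham above $p$, with weights $h+\kappa$ and the same inertial types there as $\rho$.

If $\rho$ is toral at each $\tilde v\mid p$, one can take $\Omega=p^m\Z_p^d$, with matrix entries in $E\langle\kappa/p^m\rangle$.
\end{introthm}

\begin{rem}[Automatic cases]
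By Lemma \ref{lem:auto}, assumption (2) holds at $\tilde v$ if $\pi_{\tilde v}$ is supercuspidal and one of the following is true:
\begin{enumerate}
\item its parameter is toral, and $F_{\tilde v}/\Q_p$ is tamely ramified;
\item it has depth zero, and $F_{\tilde v}/\Q_p$ is unramified;
\item $n$ is a prime different from $p$, and $F_{\tilde v}/\Q_p$ is unramified.
\end{enumerate}
\end{rem}

\begin{rem}[What is not proved]
The geometric members $\rho_\kappa$ should be automorphic, by the Fontaine--Mazur--Langlands conjecture. We do not prove this. We do not treat non-abelian wild inertia or a non-zero monodromy operator. We also do not decide whether analytic families exist for all non-toral types.
\end{rem}

\subsection{Comparison with earlier work}\label{ss:compare}

Conti \cite{Con24} takes up the question of whether eigenforms of infinite slope move in families. Under residual hypotheses, he shows that a supercuspidal family along which a Frobenius eigenvalue is interpolated by a unit has complex multiplication. Our families are not of this kind: when one weight is fixed and the others grow, their Frobenius slopes are unbounded. On the side of $p$-adic groups, Kisin--Strauch \cite{KS06} attach locally analytic representations to characters of elliptic tori.

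The relation between ramification and convergence at the de Rham point is due to Colmez \cite{Col08}; see also Marmora \cite{Mar04}. Together with \cite{GW26}, it suggested our construction, although the proofs below do not depend on these papers. Lemma \ref{lem:wild} uses the Taylor homotopy familiar from Monsky--Washnitzer cohomology. The definition of $\Omega$ is the usual Diophantine condition of small divisor theory.

The closest results to Theorem \ref{B} that we know concern sufficiently ramified cyclotomic twists \cite{RJ18}, and symplectic self-dual representations of rank two \cite{BKNO25}. The passage from local to global families by transversality follows Chenevier \cite{Che11} and Allen \cite{All16}, and rests on Thorne's vanishing theorem \cite{Tho22}.

\subsection{Conventions}
Hodge--Tate weights are the jumps of the filtration on $D_\dR(V)$, so the cyclotomic character $\chi$ has weight $-1$. Group cohomology is continuous. All radii lie in $p^{\Q}$.

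\subsection{Structure of the paper}
In \S\ref{sec:germs}--\S\ref{sec:annulus} we set up the coefficient rings and the geometry. In \S\ref{sec:reglue} we reglue modules under a splitting axiom, which is verified in \S\ref{sec:verify}. Theorems \ref{A}, \ref{C} and \ref{B} are proved in \S\ref{sec:local}, \S\ref{sec:global} and \S\ref{sec:BK} respectively.

\section{Germs and non-resonant weights}\label{sec:germs}

\begin{lemma}\label{lem:density}
Choose $N_0\ge1$ with $\ell(N_0\Z^d)\subset e\Z$ for all $(e,\ell)\in\cL$. For $k\ge\max(m,1)$, the complement of $\Omega_m$ in $p^kN_0\Z^d$ has upper density $O(p^{-k})$.
\end{lemma}
\begin{proof}
Fix $(e,\ell)$. Write $\kappa=p^kN_0\nu$ with $\nu\in\Z^d\cap[-R,R]^d$, and put $\ell'(\nu)=\ell(N_0\nu)$. If $\ell=0$ or $p^k\nmid j$, then $|j+\ell(\kappa)|_p=|j|_p\ge j^{-2}$. Otherwise write $j=p^kj'$. The inequality fails exactly when
\[|j'+\ell'(\nu)|_p<p^{-k}j'^{-2}.\]
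This congruence holds for a proportion $O(p^{-k}j'^{-2}+R^{-1})$ of the $\nu$. The integer $j'+\ell'(\nu)$ is non-zero because $e\nmid j$. Hence failure implies $p^kj'^2<|j'|+O(R)$, that is, $j'=O(R^{1/2})$. Summing over $j'$ gives the bound $O(p^{-k}+R^{-1/2})$.
\end{proof}

Dominant vectors have positive density. So the weights in Theorem \ref{A}(2) accumulate at $0$, and they can be taken arbitrarily regular.

\begin{setup}[Germs]\label{setup:germs}
Let $u=(u_1,\dots,u_q)$ be auxiliary variables, with $q\ge0$. Put
\[
A_m^{\mathrm{wt}}=\begin{cases}E\langle\kappa/p^m\rangle&\text{(analytic case)},\\ C(\Omega_m,E)&\text{(continuous case)},\end{cases}
\qquad A_m=A_m^{\mathrm{wt}}\langle u/p^m\rangle,\qquad \bar A=E[u]/(u)^2 .
\]
Setting $\kappa=0$ gives a surjection $A_m\to\bar A$. A \emph{point} of $A_m$ is a pair $x=(\kappa,u)$ with coordinates in a finite extension of $E$ and of absolute value at most $p^{-m}$; in the continuous case we require $\kappa\in\Omega_m$. The \emph{origin} is $(0,0)$.

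An object \emph{over $A$} is an object over some $A_m$, where $m$ may be increased finitely many times. For an $E$-Banach space $B$, a \emph{germ} in $B$ is an element of some $B\widehat\otimes A_m$. We repeatedly use the following fact:
\begin{equation}\label{eq:small}
\text{if a germ vanishes at the origin, its norm in $B\widehat\otimes A_m$ tends to $0$ as $m\to\infty$.}
\end{equation}
\end{setup}

\begin{lemma}\label{lem:ift}\hfill
\begin{enumerate}
\item Let $\Phi$ be an analytic map of Banach spaces, defined near $b_0$, with surjective differential at $b_0$. Every germ with value $\Phi(b_0)$ at the origin is $\Phi(b)$ for a germ $b$ with value $b_0$.
\item Let $\cV:G_K\to\GL_n(A_m)$ be continuous, with value $V:G_K\to\GL_n(\cO_E)$ at the origin. Let $X$ be an affinoid neighbourhood of $V$ in the generic fibre of the framed deformation ring. For large $m$, $\cV$ is the pullback of the universal representation along a map $\cO(X)\to A_m$.
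\end{enumerate}
\end{lemma}
\begin{proof}
Item (1). Since $E$ is discretely valued, the differential has a bounded linear right inverse. So $\Phi$ has a local analytic right inverse. By \eqref{eq:small}, it can be evaluated on germs.

Item (2). Fix $k\ge1$. By \eqref{eq:small}, $\cV\equiv V$ modulo $p^kA_m^\circ$ for large $m$. The ring $\cO_E+p^kA_m^\circ$ is an inverse limit of discrete rings, each of which is a union of finite local $\cO_E$-algebras with the residue field of $E$. So the universal property applies. For large $k$ the resulting map factors through $\cO(X)$.
\end{proof}

\begin{lemma}\label{lem:group}
Let $S$ be a profinite group with a finite normal subgroup $S_0$ such that $S/S_0\simeq\Z_p$. Let $\gamma\in S$ lift a generator, and let $\epsilon$ be the averaging idempotent of $S_0$. For a Banach representation $B$ of $S$, we have $H^2(S,B)=0$, and $H^0(S,B)$ and $H^1(S,B)$ are the kernel and cokernel of $\gamma\epsilon-1$. Restriction to an open subgroup is injective on $H^1$.
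\end{lemma}
\begin{proof}
The cohomology is computed by $\gamma-1$ on $\epsilon B$, and $\gamma\epsilon-1$ acts by $-1$ on $(1-\epsilon)B$. The last claim follows from corestriction.
\end{proof}

\section{Modules on a fundamental annulus}\label{sec:annulus}

\subsection{Regions and collars}

\begin{construction}\label{cons:Y}
Let $M/\Q_p$ be a finite Galois extension containing $K$, with maximal unramified subfield $M_0$. Put $M_\infty=M(\mu_{p^\infty})$. Let $\tilde G\supset\tilde I\supset\tilde P$ be the Galois, inertia and wild inertia groups of $M_\infty/\Q_p$, and let $G\supset I\supset P$ be those of $M_\infty/K$. They are all open in $\tilde G$. The subgroup $Z=\Gal(M_\infty/M)$ is open and central. Since $\log\chi$ has finite kernel, Lemma \ref{lem:group} applies to every open subgroup of $\tilde G$.

The Robba ring $\mathbf B^\dagger_{\mathrm{rig},M}$ has a coordinate $z\in\mathbf A_M^\dagger$ lifting a uniformizer $\bar z$ of the field of norms. Its field of constants is the maximal unramified subfield of $M_\infty$. For large $k$, the field of norms and $M(\mu_{p^k})$ have the same ring of integers modulo the square of the maximal ideal \cite{Win83}. Hence the action of $\tilde I$ on $\bar z \bmod \bar z^2$ has kernel $\tilde P$.

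Choose a complement $\tilde\mu$ of $\tilde P$ in $\tilde I$. Its order is prime to $p$. After averaging $z$, we have $g(z)=\omega(g)z$ for $g\in\tilde\mu$, where $\omega$ is a faithful character. For $g\in\tilde P$, the element $g(z)-z$ is congruent modulo $p\mathbf A_M^\dagger$ to an integral power series divisible by $z^2$. Therefore
\begin{equation}\label{eq:wild}
|g(z)-z|\le|z|^2\qquad(g\in\tilde P)
\end{equation}
when $|z|$ is close to $1$. The range is uniform in $g$, because it suffices to check finitely many topological generators.

For $r_0$ close to $1$, put
\[Y=\{r_0\le|z|\le r_0^{1/p}\}\times_{\Q_p}E .\]
This is a disjoint union of closed annuli, each with stabilizer $\tilde I$ in $\tilde G$. Frobenius maps the outer boundary of $Y$ to the inner boundary. We choose $r_0$ so that the zeros of $t$ in $Y$ all have the same radius $r_1$, with $r_0<r_1<r_0^{1/p}$. By \cite[Lem 4.9]{Ber02}, after enlarging $E$ these zeros correspond equivariantly to the embeddings $y:M(\mu_{p^k})\to E$, for some $k$. In particular, $\tilde G$ permutes them transitively.
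\end{construction}

\begin{defn}[Regions and collars]\label{def:regions}
We use two kinds of \emph{regions} $U\subset Y$. Each region has an enlargement $U^+$.
\begin{enumerate}
\item (Discs). Fix $r_1^2<r<r_1$. For a zero $y$ of $t$, put $U=U^+=\{|z-z(y)|\le r\}$ and $\partial U=\{|z-z(y)|=r\}$. The only \emph{collar} along $\partial U$ is $\partial U$ itself.
\item (Annuli). Fix $r_0<r_-<r_1<r_+<r_0^{1/p}$. For a component $U^+$ of $Y$, let $U\subset U^+$ be given by $r_-\le|z|\le r_+$. Its boundary $\partial U$ consists of two circles. A \emph{collar} along one of them is a closed concentric annulus that contains this circle in its interior and contains no zero of $t$.
\end{enumerate}
\end{defn}

By \eqref{eq:wild} and the faithfulness of $\omega$, a disc has stabilizer $\tilde P$ in $\tilde G$. The zeros of $t$ in it form one $\tilde P$-orbit, and they lie off $\partial U$. An annulus has stabilizer $\tilde I$, and its zeros form one $\tilde I$-orbit. The regions of one kind are pairwise disjoint, and together they contain all the zeros. Collars are stable under the stabilizer of their region.

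\subsection{Modules and Galois representations}

\begin{defn}
A \emph{module} over $A$, or over a finite $E$-algebra, is a finite free module on $Y$ with these coefficients, together with a continuous semi-linear $G$-action and an equivariant isomorphism from the Frobenius pullback of its restriction to the inner boundary onto its restriction to the outer boundary. For a module $\sD$ over $A$, we write $\sD^x$ for its value at a point $x$, $\sD^0$ for its value at the origin, and $\bar\sD$ for its reduction to $\bar A$.
\end{defn}

Over a finite $E$-algebra, Frobenius pullback and Galois descent turn a module into a $(\varphi,\Gamma_K)$-module over the Robba ring. This functor is fully faithful, and any given $(\varphi,\Gamma_K)$-module lies in its image once $r_0$ is close to $1$ \cite[\S I.3]{Ber08a}. We write $\sD(V)$ for the module of a representation $V$. In each argument, $r_0$ is chosen so that the finitely many initial objects and isomorphisms are defined on $Y$.

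\begin{thm}[{\cite[Thms A, C]{Ber08a}}]\label{thm:berger}
Suppose $V|_{G_M}$ is crystalline, and put $\sN=\cO_Y\otimes_{M_0\otimes E}D_\cris(V|_{G_M})$. Then $\sD(V)[1/t]=\sN[1/t]$, and the completed stalk of $\sD(V)$ at a zero $y$ of $t$ is
\[\widehat{\sD(V)}_y=\sum_j t^{-j}E[[t]]\otimes_E\Fil^jD_\dR(V)_{y|_K}.\]
Conversely, suppose $\sD(V')[1/t]\simeq\cO_Y[1/t]\otimes_{M_0\otimes E} D'$ for a $(\varphi,\Gal(M/K))$-module $D'$. Then $V'|_{G_M}$ is crystalline, and $D_\cris(V'|_{G_M})\simeq D'$.
\end{thm}

The next lemma is a form of a theorem of Kedlaya--Liu \cite{KL10}. We prove it because $A_m$ need not be affinoid.

\begin{lemma}\label{lem:galois}
Let $\sD$ be a module over $A$ with $\sD^0=\sD(V)$. There is a continuous representation $\cV$ of $G_K$ on a free $A_m$-module, for some $m$, such that $\sD\otimes A'\simeq\sD(\cV\otimes A')$ for every continuous map $A_m\to A'$ to a finite $E$-algebra. The construction is exact in $\sD$.
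\end{lemma}
\begin{proof}
Let $\widetilde{\mathbf B}_Y$ and $\widetilde{\mathbf B}_\partial$ be the perfect period rings of $\mathbb C_p^\flat$, tensored with $E$, for the interval of radii of $Y$ and for its outer endpoint. The cohomology of the structure sheaf of the Fargues--Fontaine curve \cite[Prop II.2.5]{FS21} gives an exact sequence
\[0\to E\to\widetilde{\mathbf B}_Y\xrightarrow{\varphi-1}\widetilde{\mathbf B}_\partial\to0 .\]
It remains exact after applying $\widehat\otimes A_m$.

A basis of $V$ lifts to a basis of $\sD\widehat\otimes_{\cO(Y)}\widetilde{\mathbf B}_Y$. The Frobenius matrix $Q$ of this basis equals $1$ at the origin. Apply Lemma \ref{lem:ift}(1) to $X\mapsto X\varphi(X)^{-1}$. It gives $Q=X\varphi(X)^{-1}$, and hence a Frobenius-invariant basis. So the Frobenius invariants form a free $A_m$-module $\cV$ of rank $n$, with a continuous $G_K$-action. The modules $\sD\otimes A'$ and $\sD(\cV\otimes A')$ define the same equivariant bundle on the curve, so they are isomorphic \cite[Thm A]{Ber08b}. Exactness follows from the surjectivity of $\varphi-1$.
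\end{proof}

\begin{notation}[Connections]\label{nota:nabla}
Let $C$ be a region or a collar. Let $\sH$ be a finite free module on $C$, equivariant under an open subgroup $S$ of $G$. Elements $\gamma\in Z$ close to $1$ act on $\sH(C)$ close to the identity in operator norm. So $\nabla=\log\gamma/\log\chi(\gamma)$ is defined, and it commutes with $S$. Put $df=\nabla f\cdot dt/t$. On functions this is the usual differential. The form $dt$ vanishes nowhere, and $dt/t$ is invariant. The module $\sN$ in Thm \ref{thm:berger} has a horizontal basis.
\end{notation}

\section{Axiom: boundary splitting and regluing}\label{sec:reglue}

\begin{setup}\label{setup:reglue}
Fix one kind of region. Let $\sT=\bigoplus_{i\in\Sigma}\sT_i$ be a module over $A$ whose summands are free, stable under Frobenius, and permuted by $G$. Suppose that each region $U$ carries a strict partial order $<_U$ on $\Sigma$, compatibly with the action of $G$. On $U^+$ we then have the nilpotent algebra
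\[\fn_U=\bigoplus_{i<_Uj}\Hom(\sT_j,\sT_i)\subset\mathrm{End}(\sT).\]
\end{setup}

\begin{axiom}[Boundary splitting]\label{ax:BS}
For each region $U$, its stabilizer $S\subset G$ has an open subgroup $S'$ that fixes $\Sigma$ pointwise and has the following properties for all $i<_Uj$.
\begin{enumerate}
\item[(BS-1)] $\Hom(\sT^0_j,\sT^0_i)$ has no non-zero $S'$-invariant section on $\partial U$.
\item[(BS-2)] Every cocycle of $S'$ with values in the sections of $\Hom(\sT_j,\sT_i)$ on a collar becomes a coboundary over $A$, after possibly shrinking the collar.
\end{enumerate}
\end{axiom}

Let $Y'$ be the affinoid obtained from $Y$ by removing all the sets $U\setminus\partial U$. A \emph{gluing datum} is a collection of elements $f_U\in1+\fn_U(\partial U)$ such that
\begin{equation}\label{eq:glue}
f_{gU}^{-1}\,g(f_U)\in1+\fn_{gU}(gU)\qquad(g\in G).
\end{equation}
It defines the $G$-stable closed submodule
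\[\sT(f)=\{s\in\sT(Y'):\ f_U^{-1}s|_{\partial U}\text{ extends to a section of }\sT\text{ on }U,\text{ for all }U\}.\]

\begin{prop}[Regluing]\label{prop:reglue}
Assume Axiom \ref{ax:BS}. Let $\bar\sD$ be a module over $\bar A$ with $\bar\sD[1/t]=\bar\sT[1/t]$. Suppose that at each zero $y\in U$ of $t$, the completed stalk of $\bar\sD$ is the image of that of $\bar\sT$ under an element $x_y\in1+\widehat{\bar\fn}_{U,y}[1/t]$. Then there is a gluing datum $f$ over $A$ such that $\sT(f)$ is a module lifting $\bar\sD$.
\end{prop}
\begin{proof}
We construct $f_U$ for one region in each $G$-orbit, and transport it to the other regions. Write $\fn=\fn_U$. Let $\fn^a$ be the sum of the $\Hom(\sT_j,\sT_i)$ for which $i$ and $j$ are joined by a chain of at least $a$ steps.

\emph{Step 1: a cocycle over $\bar A$.} Approximate the finitely many $x_y$ to high order by one element $\bar f\in1+\bar\fn(U^+)[1/t]$. Then $\bar\sD=\bar f\,\bar\sT$ on $U^+$. Both modules are $S$-stable, so the cocycle $\bar c(g)=\bar f^{-1}g(\bar f)$ takes values in $1+\bar\fn(U^+)$.

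\emph{Step 2: lifting.} Let $\mathfrak k$ be the kernel of $\fn(U^+)\to\bar\fn(U^+)$. The subgroups $1+(\mathfrak k\cap\fn^a)$ express $1+\fn(U^+)$ as an iterated central extension of $1+\bar\fn(U^+)$ by Banach representations of $S$. Each extension has a continuous section. The obstructions to lifting $\bar c$ lie in groups $H^2(S,-)$, which vanish by Lemma \ref{lem:group}. So $\bar c$ lifts to a cocycle $c:S\to1+\fn(U^+)$.

\emph{Step 3: splitting on the boundary.} Restrict $c$ to a collar. By (BS-2) and the injectivity of restriction to $S'$, every cocycle of $S$ in $\fn^a/\fn^{a+1}$ is a coboundary on a smaller collar. Induction on $a$ gives $f_U\in1+\fn(\partial U)$ with
\[c(g)=f_U^{-1}g(f_U)\qquad(g\in S).\]
This implies \eqref{eq:glue}. The reduction of $f_U$, multiplied by $\bar f^{-1}$, is $S$-invariant. By (BS-1) and d\'evissage in $\bar A$, this product is $1$. Hence $f_U$ lifts $\bar f$.

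\emph{Step 4: freeness.} Let $\mathcal U$ be the union of the regions. A basis of $\bar\sD\otimes_{\bar A}E$ gives a basis of $\sT^0$ on $Y'$ and, through $\bar f^{-1}$, a basis of $\sT^0$ on $\mathcal U$. Lift both bases to $\sT$. The matrix of $f$ in these bases equals $1$ at the origin. The sequence
\[0\to\cO(Y)\to\cO(Y')\oplus\cO(\mathcal U)\to\cO(\partial\mathcal U)\to0\]
is exact. By Lemma \ref{lem:ift}(1), the matrix of $f$ is therefore $X'X^{-1}$, with $X'$ invertible on $Y'$ and $X$ invertible on $\mathcal U$. (This is Cartan's lemma.) The columns of $X'$ form a basis of $\sT(f)$, and they still do so after specialization. Since $Y'$ contains the boundary of $Y$, the Frobenius structure of $\sT$ passes to $\sT(f)$.
\end{proof}

The next proposition is the reason for the de Rham property at dominant weights.

\begin{prop}[Meromorphy]\label{prop:mero}
Let $f$ be a gluing datum and $x$ a point. Suppose that $\sT_i^x[1/t]=\sN_i[1/t]$, where $\sN=\bigoplus\sN_i$ is a module and each $\sN_i$ has a horizontal basis. Suppose also that for $i<_Uj$,
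\begin{enumerate}
\item $\Hom(\sT^x_j,\sT^x_i)\subset t\Hom(\sN_j,\sN_i)$ on $U$;
\item $\Hom(\sN_j,\sN_i)$ has no non-zero $S'$-invariant section on $U$.
\end{enumerate}
Then $f_U^x$ extends to a unipotent automorphism of $\sN|_U$. Consequently $\sT(f)^x[1/t]=\sN[1/t]$, and $\sT(f)^x=f_U^x\sT^x$ on $U$.
\end{prop}
\begin{proof}
Write $f=f^x_U$ and $c(g)=f^{-1}g(f)\in1+\fn_U^x(U)$. The space $\fn^x_U(U)$ is closed in $\fn^x_U(\partial U)$. Hence
\[f^{-1}\nabla f=\lim_{\gamma\to1}\frac{c(\gamma)-1}{\log\chi(\gamma)}\in\fn^x_U(U).\]
By (1), in horizontal bases of $\sN$ we get $df/dz=fb$, where $b$ is strictly triangular and \emph{holomorphic} on $U$. For the block $(i,j)$ this reads
\[df_{ij}/dz=b_{ij}+\sum_{i<_Uk<_Uj}f_{ik}b_{kj}.\]
We argue by induction on the length of the longest chain from $i$ to $j$. So we may assume that the right side is holomorphic on $U$.

If $U$ is a disc, the derivative of the Laurent series $f_{ij}$ on $\partial U$ has no negative powers. So $f_{ij}$ has none, and it is holomorphic on $U$.

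If $U$ is an annulus, the Laurent series $f^\pm_{ij}$ on its two boundary circles have the same derivative. So they differ by a constant, and both converge on $U$. The equation $g(f)=fc(g)$ and the induction hypothesis show that $(g-1)f_{ij}^+=(g-1)f_{ij}^-$ for $g\in S'$. The constant is thus $S'$-invariant, and it vanishes by (2).
\end{proof}

\section{Verification: boundary splitting}\label{sec:verify}

We first reduce splitting to integration. In the situation of Notation \ref{nota:nabla}, let $c$ be a cocycle of $S$ in $\sH(C)$. Apply $\nabla$ to the extension of Banach representations defined by $c$. We obtain an element
\begin{equation}\label{eq:bc}
b_c=\lim_{\gamma\to1}\frac{c(\gamma)}{\log\chi(\gamma)}\in\sH(C),\qquad\text{with}\quad\nabla c(g)=(g-1)b_c\quad(g\in S).
\end{equation}
\emph{If $b_c=\nabla f$ for some $f\in\sH(C)$, then $c$ is a coboundary.} Indeed, after subtracting the coboundary of $f$ we have $b_c=0$. Exponentiating $\nabla$ shows that $c$ then vanishes on an open subgroup, and Lemma \ref{lem:group} applies.

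\subsection{The wild case}

\begin{lemma}\label{lem:wild}
Let $C$ be a collar of either kind. Let $H$ be a finite dimensional smooth representation of $P$ with $H^P=0$. Let $\sH$ be a $P$-equivariant free module on $C$ over $A$, with $\sH^0\simeq\cO_C\otimes_EH$. Then $H^0(P,\sH(C))=H^1(P,\sH(C))=0$ over $A_m$ for large $m$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:group}, the claim is that $\gamma\epsilon-1$ is invertible. By \eqref{eq:small}, it suffices to prove this at the origin. There an invariant section is horizontal, so it lies in $H^P=0$.

Let $g\in P$ and $w=g(z)-z$. Let $a$ be the centre of $C$, which is $z(y)$ or $0$. By \eqref{eq:wild}, there is $\delta<1$ with $|w|\le\delta|z-a|$ on $C$. For $f\in\cO(C)$ consider
\[F=\sum_{j\ge1}\frac{w^j}{j!}f^{(j-1)}.\]
For the Gauss norm of any radius $s$ occurring in $C$, the $j$-th term has norm at most $|j|_p^{-1}\delta^js|f|_s$. So $F\in\cO(C)$. Taylor's formula gives
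\[dF=g(f\,dz)-f\,dz.\]
Hence $P$ acts trivially on the abstract quotient $\mathcal Q=\Omega^1(C)/d\cO(C)$.

Now let $c$ be a cocycle. By \eqref{eq:bc}, the class of $b_c\,dt/t$ lies in $(\mathcal Q\otimes H)^P=\mathcal Q\otimes H^P=0$. So $b_c$ is in the image of $\nabla$, and $c$ is a coboundary.
\end{proof}

\subsection{The tame case}

\begin{notation}\label{nota:psi}
Let $\psi_1,\dots,\psi_d$ be crystalline characters of a subfield of $M$. For large $m$ put
\[\psi^\kappa=\exp\Big(\sum_a\kappa_a\log\psi_a\Big).\]
This is a character with values in $E\langle\kappa/p^m\rangle^\times$. For sufficiently divisible $N$ and $\kappa\in N\Z^d$, it specializes to the crystalline character $\prod_a\psi_a^{\kappa_a}$. It has a rank one module $\sD(\psi^\kappa)$, compatible with specialization and tensor products \cite{BeCo08}.
\end{notation}

\begin{lemma}\label{lem:tame}
Let $K''\subset M$ be a tamely ramified extension of $K$, with inertia subgroup $I'\subset I$. Assume that $\tilde\mu$ contains a complement $\mu$ of $P$ in $I'$, and put $e=|\mu|$. Let $\eta$ be a non-trivial character of $I'/P$, and let $\psi^\kappa$ be formed from crystalline characters of $G_{K''}$. Fix a boundary circle of an annulus.

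There is a rational linear form $\ell$ with the following property. In the continuous case, if $(e,\ell)\in\cL$, then \emph{(BS-2)} holds along this circle for the group $I'$ and the module $\eta\otimes\sD(\psi^\kappa)$.
\end{lemma}
\begin{proof}
\emph{Normal form.} We first work over $E\langle\kappa/p^m\rangle$. On a collar, choose a $\mu$-invariant generator $s$ of $\sD(\psi^\kappa)$ which equals $1$ at $\kappa=0$. Write
\[ds=\Big(\sum_{j\in e\Z}w_j(\kappa)z^j\Big)s\,\frac{dz}z,\qquad w_j(0)=0,\]
and put $\ell=w_0$. On a smaller collar and for larger $m$, we may multiply $s$ by $\exp(-\sum_{j\ne0}w_jz^j/j)$. Then $s$ is still $\mu$-invariant, and $ds=\ell(\kappa)s\,dz/z$.

The analytic germ $\ell$ does not depend on $s$, because a unit close to $1$ has a logarithm. Since $\psi^{\kappa+\kappa'}=\psi^\kappa\psi^{\kappa'}$, it follows that $\ell$ is additive, hence linear. For $\kappa\in N\Z^d$ the character $\psi^\kappa$ is crystalline, so its module has a non-zero $I'$-invariant section on the collar. This section is horizontal, so it is a multiple of $z^js$ with $j=-\ell(\kappa)$. It is $\mu$-invariant, so $e\mid j$. Thus $\ell(N\Z^d)\subset e\Z$, and $\ell$ is rational.

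\emph{Integration.} Let $c$ be a cocycle over $A$. Since $\mu$ is finite, we may assume that $c|_\mu=0$. Then $b_c$ is $\mu$-invariant by \eqref{eq:bc}. Write
\[b_c\,\frac{dt}t=\sum_jb_jz^js\,\frac{dz}z,\qquad b_j\in A_m.\]
The group $\mu$ acts on the $j$-th term by $\eta\omega^j$. As $\eta|_\mu\ne1$, we have $b_j=0$ for $j\in e\Z$. For all other $j$, the function $(j+\ell(\kappa))^{-1}$ is continuous on $\Omega_m$ and has norm at most $j^2$. Hence
\[f=\sum_{j\notin e\Z}\frac{b_j}{j+\ell(\kappa)}\,z^js\]
converges on every strictly smaller collar. It satisfies $\nabla f=b_c$.
\end{proof}

\section{Main theorems I: local families}\label{sec:local}

\subsection{Orderings}

\begin{construction}[cf.~\cite{How77}]\label{cons:howe}
Let $V$ be essentially tame, with $\tau$ absolutely irreducible. Choose a character of $P_K$ occurring in $\tau$, and let $W_{L_P}$ be its stabilizer in $W_K$. The group $I_{L_P}$ acts on its eigenspace through a cyclic extension of a central group, hence through an abelian group. Choose a character $\eta$ of $I_{L_P}$ occurring there, and let $W_L\subset W_{L_P}$ be its stabilizer.

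By Clifford theory, $\tau$ is induced from the $\eta$-eigenspace, which is irreducible under $W_L$. Inertia acts on this eigenspace by scalars, so it is a line. Thus $L/K$ is tamely ramified of degree $n$, and $L/L_P$ is unramified. The representation $V$ is toral if and only if $L=L_P$.

The group $I_L$ is normal in $W_K$, being the only subgroup of $I_K$ of its index that contains $P_K$. It acts on $\tau$ through $n$ distinct characters $\eta_i$, indexed by $i\in\Sigma=\Hom_K(L,\overline K)$. Two of them agree on $P_K$ if and only if their indices agree on $L_P$.

Choose $M\supset L$ over which $V$ is crystalline. The eigenspaces of $I_L$ give a Frobenius-stable decomposition $\sN=\bigoplus_{i\in\Sigma}\sN_i$ into lines permuted by $G$. They also make $D_\dR(V)$ a free $L\otimes_{\Q_p}E$-module of rank one. So $D_\dR(V)_\sigma$ is a sum of lines, indexed by the embeddings $L\to E$ extending $\sigma$. At a zero $y$ of $t$, the summand $\sN_i$ gives the line indexed by $y\circ i$.
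\end{construction}

We write $(\cdot)^{\mathrm t}$ and $(\cdot)^{\mathrm{ur}}$ for the maximal subfields that are tamely ramified, respectively unramified, over $\Q_p$.

\begin{defn}[Orderings]\label{def:ordering}
Let $V$ be essentially tame.
\begin{enumerate}
\item If $\tau$ is absolutely irreducible, an \emph{ordering} consists of a field $K\subset K'\subset L_P$ with $L/K'$ unramified, together with total orders on $\Hom(K'^{\mathrm t},E)$ and $\Hom(L^{\mathrm{ur}},E)$. We have $K'=KK'^{\mathrm t}$ and $L=K'L^{\mathrm{ur}}$. So the embeddings of $L$ above each $\sigma$ become totally ordered: we compare their restrictions first to $K'^{\mathrm t}$, and then to $L^{\mathrm{ur}}$.
\item In general, an \emph{ordering} consists of an increasing composition series of $\tau$, with absolutely irreducible quotients $\tau_1,\dots,\tau_s$ such that $\tau_a\not\simeq\tau_b(1)$ for $a<b$, together with a datum as in (1) for each $\tau_a$.
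\item An ordering defines a complete increasing flag in each $D_\dR(V)_\sigma$. Let $h_{\sigma,i}$ be the jump of the Hodge filtration induced on its $i$-th graded piece. The ordering is \emph{non-critical} if this labelling $h$ is dominant and the $\tau_a$ are pairwise non-isomorphic. We call $V$ \emph{non-critical} if it has such an ordering.
\end{enumerate}
\end{defn}

Orderings always exist. Indeed, $\tau$ is the direct sum of its generalized isotypic parts, and we may list the part of $\tau_b$ before that of $\tau_b(1)$. For regular weights, $h$ is dominant exactly when the flag is opposite to the Hodge flag.

\begin{lemma}\label{lem:auto}
Suppose that $\tau$ is absolutely irreducible and the weights are regular. Then $V$ is non-critical in each of the following cases:
\begin{enumerate}
\item $V$ is toral and $K/\Q_p$ is tamely ramified;
\item $L/\Q_p$ is unramified.
\end{enumerate}
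If $K/\Q_p$ is unramified, and $n$ is prime or $\tau(P_K)=1$, then one of these cases occurs.
\end{lemma}
\begin{proof}
Take $K'=L$ in case (1), and $K'=K$ in case (2). The lines in the spaces $D_\dR(V)_\sigma$ can then be ordered arbitrarily and independently. Every complete flag is opposite to some coordinate flag. For the last claim, note that $L_P$ equals $K$ or $L$.
\end{proof}

\subsection{The irreducible case}

Theorem \ref{A} is the case $q=0$ of the following result. The variables $u$ are needed in \S\ref{sec:global}.

\begin{thm}\label{thm:local}
Let $V$ be essentially tame, with an ordering and its labelling $h$. Let $\bar V$ be a potentially crystalline deformation of $V$ to $\bar A$. Assume that $q=0$ or that the ordering is non-critical.

There are a resonance datum, an integer $N\ge1$, and a representation $\cV$ over $A$ lifting $\bar V$, with the following property. Call a point $x=(\kappa,u)$ \emph{classical} if $\kappa\in N\Z^d$ and $h+\kappa$ is dominant. At every classical point, $\cV_x$ is de Rham, with weights $h+\kappa$ and the inertial type of $V$. If $V$ is toral, one can take $A$ in the analytic case.
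\end{thm}

\begin{proof}[Proof for absolutely irreducible $\tau$]
Choose $M\supset L$ over which $\bar V$ is crystalline. Let $I'$ be the image of $I_L$ in $G$. Choose $\tilde\mu$ to contain a complement of $P$ in $I'$. Using the ordering, we index the coordinates of $h$ and $\kappa$ by the embeddings $a:L\to E$.

\emph{Step 1: orders.} A zero $y$ of $t$ orders $\Sigma$, by comparing the embeddings $y\circ i$. This rule is $G$-equivariant. Call the fibres of $\Sigma\to\Sigma'=\Hom_K(K',\overline K)$ \emph{blocks}. They are intervals for each of these orders. The group $\tilde P$ fixes all conjugates of $K'^{\mathrm t}$, so the order of the blocks depends only on the disc containing $y$. The group $\tilde I$ fixes $L^{\mathrm{ur}}$, so the order inside each block depends only on the annulus containing $y$.

\emph{Step 2: three modules over $\bar A$.} Put $\bar\sD=\sD(\bar V)$, and let $\bar\sN=\bigoplus\bar\sN_i$ be the analogue of $\sN$ for $\bar V$. Let $\bar\sT=\bigoplus\bar\sT_i\subset\bar\sN[1/t]$ be the module whose stalk at $y$ is $\bigoplus_i t^{-h_{y\circ i}}\bar\sN_i$. By Thm \ref{thm:berger}, we have
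\[\widehat{\bar\sD}_y=x_y\widehat{\bar\sT}_y\]
for a constant matrix $x_y$ which is unipotent and upper triangular for the order of $y$. For $q=0$ this is the Bruhat decomposition. In the non-critical case, it holds because opposite flags remain opposite over $\bar A$.

Factor $x_y=x''_yx'_y$, with $x'_y$ block diagonal and $x''_y$ block unipotent. The lattice $x'_y\widehat{\bar\sT}_y$ is the graded lattice of $\widehat{\bar\sD}_y$ for the filtration by blocks. So these lattices are independent of choices and are permuted by $G$. They define a module $\bar\sJ=\bigoplus_{\alpha\in\Sigma'}\bar\sJ_\alpha$ inside $\bar\sN[1/t]$. We lift $\bar\sT$, $\bar\sJ$ and $\bar\sD$ in turn.

\emph{Step 3: lifting $\bar\sT$.} This module is induced from a rank one module for $L$. That module differs from its constant deformation by a crystalline deformation of the trivial character. Such a deformation is unramified, so it lifts to an unramified character $\xi$ over $A$. For each $a:L\to E$, choose a crystalline character $\psi_a$ of $G_L$ with weight $1$ at $a$ and weight $0$ elsewhere. Twist the constant rank one module by $\xi\psi^\kappa$, and let $\sT=\bigoplus\sT_i$ be its induction.

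Then $\sT$ lifts $\bar\sT$. At a point $x$ with $\kappa\in N\Z^d$, we have $\sT^x[1/t]=\sN^x[1/t]$, where $\sN^x=\bigoplus\sN_i^x$ comes from a $(\varphi,\Gal(M/K))$-module with the same inertia action as $\tau$. The stalk of $\sT_i^x$ at $y$ is
\begin{equation}\label{eq:stalk}
t^{-(h+\kappa)_{y\circ i}}\,\sN^x_i .
\end{equation}

\emph{Step 4: lifting $\bar\sJ$.} Apply Set-up \ref{setup:reglue} to $\sT$, using the annuli and the orders inside the blocks. Take $S'=I'$. Axiom (BS-1) holds because $\eta_i\ne\eta_j$.

On a collar, $\Hom(\sT_j,\sT_i)$ is $I'$-equivariantly isomorphic to $(\eta_i/\eta_j)\otimes\sD(\psi_{ij}^\kappa)$. Here $\psi^\kappa_{ij}$ is the ratio of two conjugates of $\psi^\kappa$, viewed as a character of the Galois closure of $L/K$; the unramified twist does not affect the action of $I'$. If $\eta_i/\eta_j$ is non-trivial on $P$, then (BS-2) follows from Lemma \ref{lem:wild}. Otherwise it follows from Lemma \ref{lem:tame}, provided that we put the finitely many resulting pairs $(e,\ell)$ into $\cL$. The second case does not occur if $V$ is toral.

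Prop \ref{prop:reglue} now gives a lift $\sJ=\sT(f')$ of $\bar\sJ$. The datum $f'$ is block diagonal. So $\sJ=\bigoplus_\alpha\sJ_\alpha$, and each summand is free by the argument in Step 4 of that proof.

\emph{Step 5: lifting $\bar\sD$.} Apply Set-up \ref{setup:reglue} to $\sJ=\bigoplus_\alpha\sJ_\alpha$, using the discs and the orders of the blocks. Take $S'=P$. Since $K'\subset L_P$, distinct blocks have no character of $P$ in common. So Lemma \ref{lem:wild} gives Axiom \ref{ax:BS}. Prop \ref{prop:reglue} gives a lift $\sD=\sJ(f'')$ of $\bar\sD$. Lemma \ref{lem:galois} then gives a representation $\cV$ lifting $\bar V$.

\emph{Step 6: classical points.} Let $x$ be classical. Since $h+\kappa$ is dominant, \eqref{eq:stalk} gives hypothesis (1) of Prop \ref{prop:mero} for $f'$. Hypothesis (2) holds because $\eta_i\ne\eta_j$. So near each zero $y$, the module $\sJ^x_\alpha$ is the image of $\bigoplus_{i\in\alpha}\sT^x_i$ under an automorphism of $\sN^x_\alpha=\bigoplus_{i\in\alpha}\sN^x_i$. In particular, near $y$,
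\[t^{-m_\alpha}\sN_\alpha^x\subset\sJ_\alpha^x\subset t^{-m'_\alpha}\sN^x_\alpha,\]
where $m_\alpha$ and $m'_\alpha$ are the least and the greatest of the $(h+\kappa)_{y\circ i}$ for $i\in\alpha$.

If $\alpha<\beta$, then $m'_\alpha<m_\beta$. Hence $\Hom(\sJ^x_\beta,\sJ_\alpha^x)\subset t\Hom(\sN^x_\beta,\sN^x_\alpha)$ on the disc, and Prop \ref{prop:mero} applies to $f''$ as well. Therefore $\sD^x[1/t]=\sN^x[1/t]$, and at each zero $\sD^x$ is the image of $\sT^x$ under an automorphism of $\sN^x$. By Thm \ref{thm:berger}, $\cV_x$ is potentially crystalline, with weights $h+\kappa$ and inertial type $\tau|_{I_K}$.
\end{proof}

\subsection{The general case}
The remaining argument is the usual construction of paraboline families, cf.~\cite{BC09,Che11}.

\begin{proof}[End of the proof of Thm \ref{thm:local}]
The composition series of $\tau$ induces a filtration of $\sD(V)$ by saturated submodules, with graded pieces $\sD_a$. It lifts to a filtration of $\sD(\bar V)$ whose graded pieces $\bar\sD_a$ are potentially crystalline deformations of the $\sD_a$. For $q=0$ there is nothing to prove. In the non-critical case the $\tau_a$ are distinct, so $D_\cris(\bar V|_{G_M})$ splits accordingly, and the Hodge flags remain in opposite position.

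Rescale Frobenius on $\sD_a$ so that its slope is zero. Being irreducible, it is then \'etale, and so is $\bar\sD_a$. We obtain representations $V_a$ and $\bar V_a$. The irreducible case gives families $\cV_a$, each using its own share of the variables $\kappa$. We take the union of their resonance data and a common multiple of their integers $N$.

Let $\fX_a$ be the framed deformation space containing $V_a$. Let $X$ be an affinoid neighbourhood of $((V_a)_a,0)$ in $\prod_a\fX_a\times\mathbb A^q$. The tuple $((\bar V_a)_a,u)$ defines a surjection $\cO(X)\to\bar A$. Undoing the rescaling on the universal modules gives lifts of the $\bar\sD_a$ to $X$.

We lift the successive extensions one at a time. For $a<b$, the group $H^2(\Hom(\sD_b,\sD_a))$ is dual to $\Hom_{\varphi,\Gamma}(\sD_a,\sD_b(1))$ \cite{Liu08}. It vanishes because $\tau_a\not\simeq\tau_b(1)$. By \cite[\S4.4]{KPX14}, $(\varphi,\Gamma)$-cohomology over $X$ is computed by a perfect complex in degrees $[0,2]$, compatibly with base change. After shrinking $X$, the complex governing each extension therefore lies in degrees $[0,1]$. Its $H^1$ then surjects onto the $H^1$ over $\bar A$. So the filtered module $\sD(\bar V)$ lifts to $X$.

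By Lemma \ref{lem:ift}(2), the tuple $((\cV_a)_a,u)$ defines a map $\cO(X)\to A_m$. Pull back the lifted module along this map, increasing $r_0$ if necessary, and apply Lemma \ref{lem:galois}. This gives $\cV$.

At a classical point the graded pieces are de Rham, and at each embedding their weights increase strictly along the filtration. Such an extension is de Rham, because $H^1(G_K,\mathbb C_p(j))=0$ for $j\ge1$. Its weights and inertial type are those of the sum of its graded pieces.
\end{proof}

\section{Main theorems II: global families}\label{sec:global}

We keep the notation of Theorem \ref{C}. Extend $\rho$ to $\tilde\rho:G_{F^+,\mathcal S}\to\mathcal G_n(E)$, where $\mathcal G_n$ is the group of \cite[\S2.1]{CHT08}. Let $W=\mathfrak{gl}_n(E)$ with the adjoint action, and let $G_v$ denote a decomposition group. We use three known results.
\begin{enumerate}
\item[(a)] For each real place $v$, $\dim H^0(G_v,W)=n(n-1)/2$ \cite{BC11}.
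\item[(b)] For each finite place $v$, $H^2(G_v,W)=0$. This follows from local-global compatibility and the genericity of $\pi$; see \cite[\S1.1, \S2.1]{All16}.
\item[(c)] Under assumption (1) of Theorem \ref{C}, $H^1_f(F^+,W)=0$ \cite{Tho22}.
\end{enumerate}

\begin{lemma}\label{lem:transverse}
We have $H^2(G_{F^+,\mathcal S},W)=0$, and restriction is an isomorphism
\[H^1(G_{F^+,\mathcal S},W)\xrightarrow{\ \sim\ }\bigoplus_{v\mid p}H^1(G_v,W)/H^1_f(G_v,W).\]
\end{lemma}
\begin{proof}
For finite $v\nmid p$, (b) gives $H^1(G_v,W)=H^1_f(G_v,W)$. So the map is injective by (c). By (b) and the regularity of the weights, its target has dimension $[F^+:\Q]\,n(n+1)/2$. By (a) and the global Euler characteristic formula, this number equals $\dim H^1-\dim H^0-\dim H^2$ for the group $G_{F^+,\mathcal S}$. Both claims follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
For each $v\mid p$, choose cocycles $c_{v,1},c_{v,2},\dots$ giving a basis of $H^1_f(G_v,W)$. Apply Thm \ref{thm:local} to a non-critical ordering and to the potentially crystalline deformation
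\[\Big(1+\sum_iu_{v,i}c_{v,i}\Big)\rho|_{G_{F_{\tilde v}}}.\]
We obtain families $\cV_v(\kappa_v,u_v)$. Put $\kappa=(\kappa_v)_v$ and $u=(u_v)_v$. Take the union of the resonance data and a common multiple $N$. If all the local representations are toral, we work in the analytic case.

Let $\fX$ be the rigid space of framed deformations of $\tilde\rho$ with fixed multiplier. Let $\fX_v$ be the local framed deformation space at $\tilde v$. By Lemma \ref{lem:transverse} and (b), these spaces are smooth at the given points. Their tangent spaces are the corresponding spaces of $1$-cocycles. Choose local coordinates on them. By Lemma \ref{lem:ift}(2), the expression
\[\Phi(\kappa;\rho',(g_v)_v,u)=\Big(\rho'|_{G_{F_{\tilde v}}}-g_v\,\cV_v(\kappa_v,u_v)\,g_v^{-1}\Big)_{v\mid p}\]
makes sense in these coordinates, for $\rho'\in\fX$ near $\tilde\rho$ and $g_v\in\GL_n$ near $1$. It is a tuple of convergent power series in $w=(\rho',(g_v)_v,u)$, with coefficients in $A_m^{\mathrm{wt}}$. It vanishes at the base point.

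At the base point, the image of $\partial\Phi/\partial w$ contains the restrictions of all global cocycles, all local coboundaries, and the cocycles $c_{v,i}$. By Lemma \ref{lem:transverse}, this differential is surjective. Restrict $w$ to a linear subspace on which it is bijective. By \eqref{eq:small}, Hensel's lemma applies in the Banach algebra $A_m^{\mathrm{wt}}$ for large $m$. It gives a solution $w(\kappa)$ of $\Phi=0$ whose value at $\kappa=0$ is the base point.

The first component of $w(\kappa)$ is an $A^{\mathrm{wt}}_m$-valued point of $\fX$. It gives a polarized family $\rho_\kappa$, unramified outside $\mathcal S$, with $\rho_0=\rho$. By construction,
\[\rho_\kappa|_{G_{F_{\tilde v}}}\simeq\cV_v(\kappa_v,u_v(\kappa)).\]
If $\kappa\in\Omega\cap N\Z^d$ and $h+\kappa$ is dominant, then $(\kappa_v,u_v(\kappa))$ is a classical point. So Thm \ref{thm:local} gives the required properties at $\tilde v$. The polarization gives them at the conjugate place.
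\end{proof}

\section{Addendum: Bloch--Kato subspaces}\label{sec:BK}

Theorem \ref{B} follows from Lemma \ref{lem:auto} and the next result. Note that an irreducible toral $\tau$ of dimension at least $2$ has $\tau^{P_K}=0$.

\begin{thm}\label{thm:BK}
Suppose that $K/\Q_p$ is tamely ramified, that $\tau$ is absolutely irreducible with $\tau^{P_K}=0$, and that the ordering is non-critical. Let $\cV$ be the family constructed in Thm \ref{thm:local}. There are cocycles $c_1,\dots,c_s$ of $G_K$ in $\cV$, defined over $A$, with the following property. They specialize to a basis of $H^1_f(G_K,\cV_x)$ at every classical point $x$ for which $h+\kappa$ and $h$ are negative at the same indices.
\end{thm}
\begin{proof}
Keep the notation of the proof of Thm \ref{thm:local}. Since $L/\Q_p$ is tamely ramified, the embedding $y\circ i$ depends only on $i$ and on the disc $U$ containing $y$. The indices $i$ with $h_{y\circ i}<0$ form an initial segment of $\Sigma$. Both regluings are upper triangular on $U$. So this segment defines a $P$-stable subbundle $\sD_U^-\subset\sD|_U$.

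Let $\sN^{x,-}_U$ be the sum of the corresponding lines $\sN_i^x$. By Step 6 of that proof, at each point $x$ as in the statement we have
\begin{equation}\label{eq:minus}
\sD_U^{x,-}\subset t\,\sN_U^{x,-},\qquad \sD_U^{x,-}[1/t]=\sN_U^{x,-}[1/t].
\end{equation}
The origin is such a point.

Since $D_\cris(V)=0$, the Bloch--Kato exponential is an isomorphism $D_\dR(V)/\Fil^0\simeq H^1_f(G_K,V)$. By non-criticality, the lines of negative weight span a complement of $\Fil^0$. Let $v$ lie in this complement. Up to sign, the extension $\exp(v)$ corresponds to the submodule of $(\sD^0\oplus\cO_Y)[1/t]$ generated at each zero of $t$ by $\sD^0$ and $(v,1)$.

Now take the module $\sD\oplus\cO_Y$, the discs, and the square-zero algebras $\fn_U=\Hom(\cO_Y,\sD_U^-)$. Since $\tau^{P_K}=0$, Lemma \ref{lem:wild} shows that $\fn_U(\partial U)$ has no $P$-cohomology. So the proof of Prop \ref{prop:reglue} applies without change, with $E$ in place of $\bar A$. It lifts $\exp(v)$ to an extension of $\cO_Y$ by $\sD$. Lemma \ref{lem:galois} turns this extension into a cocycle of $G_K$ in $\cV$.

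At a point $x$ as in the statement, \eqref{eq:minus} allows us to use the disc case of the proof of Prop \ref{prop:mero}. It shows that the extension splits after inverting $t$. So its class lies in $H^1_f(G_K,\cV_x)$.

Let $v$ run through a basis of the complement, and call the resulting cocycles $c_1,\dots,c_s$. At the origin, these cocycles and the coboundaries of a basis of $V$ are linearly independent, since $V^{G_K}=0$. By \eqref{eq:small}, they stay independent at all points of $A_m$ for large $m$. Finally, $\dim H^1_f(G_K,\cV_x)$ is the number of negative entries of $h+\kappa$, which is $s$.
\end{proof}

\begin{thebibliography}{BKNO25}
\bibitem[All16]{All16} P. Allen, \emph{Deformations of polarized automorphic Galois representations and adjoint Selmer groups}, Duke Math. J. 165 (2016).
\bibitem[BC09]{BC09} J. Bella\"iche, G. Chenevier, \emph{Families of Galois representations and Selmer groups}, Ast\'erisque 324 (2009).
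\bibitem[BC11]{BC11} J. Bella\"iche, G. Chenevier, \emph{The sign of Galois representations attached to automorphic forms for unitary groups}, Compos. Math. 147 (2011).
\bibitem[BD21]{BD21} C. Breuil, Y. Ding, \emph{Bernstein eigenvarieties}, arXiv:2109.06696.
\bibitem[BeCo08]{BeCo08} L. Berger, P. Colmez, \emph{Familles de repr\'esentations de de Rham et monodromie $p$-adique}, Ast\'erisque 319 (2008).
\bibitem[Ber02]{Ber02} L. Berger, \emph{Repr\'esentations $p$-adiques et \'equations diff\'erentielles}, Invent. Math. 148 (2002).
\bibitem[Ber08a]{Ber08a} L. Berger, \emph{\'Equations diff\'erentielles $p$-adiques et $(\varphi,N)$-modules filtr\'es}, Ast\'erisque 319 (2008).
\bibitem[Ber08b]{Ber08b} L. Berger, \emph{Construction de $(\varphi,\Gamma)$-modules: repr\'esentations $p$-adiques et $B$-paires}, Algebra Number Theory 2 (2008).
\bibitem[BKNO25]{BKNO25} A. Burungale, S. Kobayashi, K. Nakamura, K. Ota, \emph{A local sign decomposition for symplectic self-dual Galois representations of rank two}, arXiv:2508.17776.
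\bibitem[Che11]{Che11} G. Chenevier, \emph{On the infinite fern of Galois representations of unitary type}, Ann. Sci. \'Ec. Norm. Sup\'er. 44 (2011).
\bibitem[CHT08]{CHT08} L. Clozel, M. Harris, R. Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IH\'ES 108 (2008).
\bibitem[Col08]{Col08} P. Colmez, \emph{Conducteur d'Artin d'une repr\'esentation de de Rham}, Ast\'erisque 319 (2008).
\bibitem[Con24]{Con24} A. Conti, \emph{$p$-adic rigidity of eigenforms of infinite slope}, arXiv:2403.16918.
\bibitem[FS21]{FS21} L. Fargues, P. Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.
\bibitem[GW26]{GW26} H. Gao, Y. Wang, \emph{Galois representations over convergent de Rham period ring}, arXiv:2604.21605.
\bibitem[How77]{How77} R. Howe, \emph{Tamely ramified supercuspidal representations of $\mathrm{Gl}_n$}, Pacific J. Math. 73 (1977).
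\bibitem[Kis03]{Kis03} M. Kisin, \emph{Overconvergent modular forms and the Fontaine--Mazur conjecture}, Invent. Math. 153 (2003).
\bibitem[KL10]{KL10} K. Kedlaya, R. Liu, \emph{On families of $(\varphi,\Gamma)$-modules}, Algebra Number Theory 4 (2010).
\bibitem[KPX14]{KPX14} K. Kedlaya, J. Pottharst, L. Xiao, \emph{Cohomology of arithmetic families of $(\varphi,\Gamma)$-modules}, J. Amer. Math. Soc. 27 (2014).
\bibitem[KS06]{KS06} M. Kisin, M. Strauch, \emph{Locally analytic cuspidal representations for $\GL_2$ and related groups}, J. Inst. Math. Jussieu 5 (2006).
\bibitem[Liu08]{Liu08} R. Liu, \emph{Cohomology and duality for $(\varphi,\Gamma)$-modules over the Robba ring}, Int. Math. Res. Not. (2008).
\bibitem[Mar04]{Mar04} A. Marmora, \emph{Irr\'egularit\'e et conducteur de Swan $p$-adiques}, Doc. Math. 9 (2004).
\bibitem[RJ18]{RJ18} J. Rodrigues Jacinto, \emph{$(\varphi,\Gamma)$-modules de de Rham et fonctions $L$ $p$-adiques}, Algebra Number Theory 12 (2018).
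\bibitem[Tho22]{Tho22} J. Thorne, \emph{On the vanishing of adjoint Bloch--Kato Selmer groups of irreducible automorphic Galois representations}, arXiv:2207.04925.
\bibitem[Win83]{Win83} J.-P. Wintenberger, \emph{Le corps des normes de certaines extensions infinies de corps locaux; applications}, Ann. Sci. \'Ec. Norm. Sup\'er. 16 (1983).
\end{thebibliography}

\end{document}
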